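\documentclass{amsart}
\usepackage{amsthm,amssymb,amsmath}

\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\frg{\mathfrak{g}}
\def\frt{\mathfrak{t}}
\def\fru{\mathfrak{u}}
\def\frq{\mathfrak{q}}
\def\frh{\mathfrak{H}}
\def\frr{\mathfrak{R}}
\def\calA{\mathcal{A}}
\def\calE{\mathcal{E}}
\def\calG{\mathcal{G}}
\def\calM{\mathcal{M}}
\def\calN{\mathcal{N}}
\def\calO{\mathcal{O}}
\def\calU{\mathcal{U}}
\def\OO{\mathbb{O}}
\def\tO{\widetilde{\mathbb{O}}}
\def\bI{\mathbf{I}}
\def\tilW{\widetilde{W}}
\def\xch{\mathbb{X}^*}
\def\xcoch{\mathbb{X}_*}
\def\Td{T^\vee}
\def\Hc{\textup{H}_c}
\def\Bun{\textup{Bun}}
\def\rs{\textup{rs}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bind}{Bind}
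\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\SL}{SL}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{cons}[subsubsection]{Construction}
\newtheorem{exam}[subsubsection]{Example}
\numberwithin{equation}{section}

\title{The spectrum of global Springer representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H60, 20F55; Secondary 14D24, 17B08}

\begin{document}

\begin{abstract}
The affine Weyl group acts on the compactly supported cohomology of every parabolic Hitchin fiber, so each cohomology group is a quasi-coherent sheaf on the dual torus. We prove that this sheaf is coherent, and that its associated subvarieties are translates of connected centers of dual Levi subgroups by elliptic endoscopic elements. There is no condition on the point of the Hitchin base or on the twisting divisor. For the top cohomology of the global nilpotent cone, we show that the Levi subgroups are governed by birational induction of nilpotent covers, and that every irreducible representation of the affine Weyl group occurs.
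\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the question of which representations of the affine Weyl group appear in global Springer theory.

\subsection{Which representations occur?}
Let $G$ be a complex semisimple group with maximal torus $T$ and Weyl group $W$. Let $\tilW=\xcoch(T)\rtimes W$.

\subsubsection{The classical theory}
The group $W$ acts on the cohomology of all Springer fibers. The fibers over regular semisimple elements only give the regular representation. The Springer correspondence is found at the other extreme, over the nilpotent cone, where every irreducible representation of $W$ appears in top degree (\cite{BM}).

\subsubsection{The local theory}
Lusztig (\cite{L96}) let $\tilW$ act on the homology of affine Springer fibers. A $\tilW$-module is a $W$-equivariant quasi-coherent sheaf on the dual torus $\Td$. One therefore asks whether this sheaf is coherent, and what its support (the {\em spectrum}) is. For regular semisimple elements, finite generation is studied in \cite{BV}, and the spectrum is controlled by the component group of the centralizer (\cite{Y3}).

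\subsubsection{The global theory}
In \cite{Y1}, Yun constructed an action of $\tilW$ on the cohomology of parabolic Hitchin fibers over the anisotropic locus. In \cite{Y2} he extended it to the locus of reduced cameral curves. There the spectrum is controlled by the component group of Ng\^o's Picard stack (\cite{Ngo}, \cite{Y3}). This is how endoscopy enters the theory.

All of these results concern Higgs fields that are generically regular semisimple. They leave out the fibers with non-reduced cameral curve, and in particular the global nilpotent cone of Laumon (\cite{La}). Such fibers are stacks of infinite type, and the Picard stack need not have a dense orbit on their components. Our purpose is to describe the spectrum on the entire Hitchin base.

\subsection{Main results}
Let $X$ be a smooth connected projective complex curve of genus $g$, with a point $x$ and an arbitrary divisor $D$. Let $\calM$ be the stack of $D$-twisted $G$-Higgs bundles on $X$ with a compatible Borel reduction at $x$. Let $f:\calM\to\calA$ be the Hitchin map. We impose no stability condition.

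Call a subvariety of $\Td$ {\em endoscopic} if it is a connected component of $(\Td)^{W'}$ for some subgroup $W'\subset W$. There are finitely many of them. Each has the form $\kappa\cdot Z(L^\vee)^\circ$, where $L^\vee\supset\Td$ is a Levi subgroup of the dual group and $\kappa$ has finite order. The element $\kappa$ is {\em elliptic} in $L^\vee$, meaning that its stabilizer in $W_L$ fixes only the central directions in $\Lie\Td$.

Let $Y$ be the preimage in $\calM$ of a locally closed subset of $\calA$, for example a single fiber. For a Levi subgroup $L$ of $G$, let $Y_L$ be the preimage of the same subset in the Hitchin stack of $L$.

\begin{thmA}[See Th. \ref{th:fg} and Th. \ref{th:spec}]
\begin{enumerate}
\item[]
\item Each $\Hc^i(Y)$ is finitely generated over $\Ql[\xcoch(T)]$.
\item Every associated subvariety of the coherent sheaf $\Hc^i(Y)$ on $\Td$, embedded or not, is endoscopic.
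\item If a translate of $Z(L^\vee)^\circ$ lies in the support of $\Hc^i(Y)$, then $Y_L\neq\emptyset$. The maximum over $i$ of the dimensions of these supports is the maximum of $\dim Z(L)$ over all $L$ with $Y_L\neq\emptyset$.
\end{enumerate}
\end{thmA}

In particular, the eigenvalue of any eigenvector of the lattice, on any Hitchin fiber, belongs to the finite set of elliptic elements of $\Td$. The theorem has the shape of Langlands' spectral decomposition: there is a discrete part, and there are continuous families indexed by Levi subgroups.

Part (2) comes from an additional symmetry. For a $W$-invariant function $z$ on $\Td$, let $\grad z$ be its gradient vector field for the nondegenerate $W$-invariant form of Lem. \ref{l:theta}.

\begin{thmB}[See Th. \ref{th:conn}]
Let $Y\subset\calM$ be any locally closed substack that is stable under Hecke modifications. For each $z$ there is an operator $\nabla_z$ on $\Hc^i(Y)$ such that
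\[
[\nabla_z,r]=(\grad z)(r)\qquad\text{for all }r\in\Ql[\xcoch(T)].
\]
\end{thmB}

Now take $D=K_X+x$. Then $\calN=f^{-1}(0)$ is the parabolic global nilpotent cone. A point of $\calN$ determines a nilpotent orbit $\OO$ at the generic point of $X$. Its monodromy determines a connected $G$-equivariant cover $\tO$ of $\OO$. Accordingly, the top cohomology $\mathsf{H}$ of $\calN$ has a $\tilW$-stable filtration with graded pieces $\mathsf{H}_{\tO}$. By \cite{LMM}, the cover $\tO$ is birationally induced from a birationally rigid cover $\tO_L$ of a Levi subgroup $L$, and this pair is unique up to conjugacy.

\begin{thmC}[See Th. \ref{th:nilp}]
\begin{enumerate}
\item[]
\item The associated subvarieties of $\mathsf{H}_{\tO}$ are endoscopic, and their Levi subgroups contain conjugates of $L$. In particular, if $\tO$ is birationally rigid, then $\mathsf{H}_{\tO}$ is finite-dimensional with elliptic eigenvalues.
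\item If the equivariant fundamental group of $\tO_L$ is generated by at most $g$ elements, then the support of $\mathsf{H}_{\tO}$ contains a translate of $Z(L^\vee)^\circ$.
\item Every irreducible representation of $\tilW$ is a subquotient of $\mathsf{H}$.
\end{enumerate}
\end{thmC}

So for large $g$, the finite-dimensional pieces are exactly those of the birationally rigid covers. Each such cover for $G$ then determines a nonempty set of elliptic semisimple classes in the dual group. We compute these classes only in examples (Example \ref{ex:small}). We also do not compute the multiplicities of the associated subvarieties in Theorem A.

\subsection{Methods and earlier work}
The $\tilW$-action itself is the expected one. We construct it by graph-like correspondences as in \cite{Y1}, but on a local model, in the manner of \cite{BFN} and \cite{HKW}. Lem. \ref{l:theta} is a specialization of the double affine Hecke relations of \cite{Y2}.

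To define $\nabla_z$, we perform a spherical Hecke modification at a point $y$, integrate over all $y\in X$, and take the commutator with the determinant class. The gradient appears where $y$ collides with $x$, in the degeneration introduced by Gaitsgory (\cite{Ga}). The idea that such commutators behave like Hamiltonian vector fields goes back to Polishchuk for Jacobians (\cite{Po}). Hausel--Mellit--Minets--Schiffmann (\cite{HMMS}) used it to prove $P=W$ in type $A$; for $P=W$ for general groups see \cite{Su}. Here it is used for a different purpose, namely to take over the role of the Picard stack.

The proof of finite generation uses Harder--Narasimhan truncation. It is close in spirit to \cite{DG}, and to Xue's finiteness theorem for shtukas (\cite{Xue}).

The components of the global nilpotent cone are studied in \cite[Sec. 2.10]{BD}, \cite{Bo} and \cite{Ser}. We do not need to classify them. A filtration of automorphic sheaves by nilpotent orbits, and its relation to induced orbits, is discussed in \cite{Ly}.

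Sec. \ref{s:not} sets up notation. Sec. \ref{s:op} constructs the operators and proves Theorem B. Sec. \ref{s:fg} and Sec. \ref{s:spec} prove Theorem A, and Sec. \ref{s:nilp} proves Theorem C. App. \ref{s:corr} lists the facts about correspondences that we use.

\section{Notations and conventions}\label{s:not}

\subsection{Cohomology}
Our stacks are Artin stacks locally of finite type over $\mathbb{C}$, with affine stabilizers. We use $\Ql$-coefficients (\cite{LO}) and drop Tate twists. For a stack $Y$, the group $\Hc^i(Y)$ is the direct limit of the $\Hc^i(U)$ over the open substacks $U$ of finite type.

\subsection{The group}
Fix $T\subset B\subset G$, with Lie algebras $\frt\subset\mathfrak{b}\subset\frg$. Let $\Delta$ be the set of simple roots and $\rho$ the half-sum of the positive roots. Let $\bI\subset G[[t]]$ be the Iwahori subgroup. We set
\[
R=\Ql[\xcoch(T)],\qquad \Td=\Spec R,\qquad z_\lambda=\sum_{\nu\in W\lambda}e^\nu\in R^W .
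\]
For $\xi\in\xch(T)_\QQ$, the derivation $\partial_\xi$ of $R$ sends $e^\nu$ to $\langle\xi,\nu\rangle e^\nu$.

For each $\alpha\in\Delta$, fix a positive multiple $\lambda_\alpha\in\xcoch(T)$ of the corresponding fundamental coweight, and write $z_\alpha=z_{\lambda_\alpha}$. For $I\subset\Delta$, let $Q_I=L_IU_I$ be the standard parabolic subgroup whose Levi subgroup has simple roots $\Delta-I$. Thus $Z(L_I^\vee)^\circ$ has dimension $|I|$.

\subsection{The Hitchin stack}
Let $\calG$ be the smooth affine group scheme over $X$ obtained from $G\times X$ by dilating along $B$ at $x$. The stack $\Bun$ of $\calG$-torsors classifies $G$-torsors with a $B$-reduction at $x$. For $\calE\in\Bun$, let $\frg_\calE$ be the adjoint bundle of the underlying $G$-torsor. Let $\ad(\calE)\subset\frg_\calE$ be the subsheaf preserving the $B$-reduction. Then
\[
\calM=\{(\calE,\varphi):\ \calE\in\Bun,\ \varphi\in\textup{H}^0(X,\ad(\calE)(D))\}.
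\]
The map $f:\calM\to\calA$ evaluates the invariant polynomials on $\varphi$. For a Levi subgroup $L$, the stack $\calM_L$ is defined in the same way, and it also maps to $\calA$.

\begin{defn}
A locally closed substack $Y\subset\calM$ is {\em Hecke-stable} if it contains every point of $\calM$ that is isomorphic, over a dense open subset of $X$, to a point of $Y$.
\end{defn}

Preimages of locally closed subsets of $\calA$ are Hecke-stable.

We use two kinds of classes in $\textup{H}^2(\Bun)$. For $\xi\in\xch(T)$, the $B$-reduction at $x$ gives a line bundle, whose first Chern class we also call $\xi$. The {\em determinant class} is $\theta=c_1(\det\mathbf{R}\Gamma(X,\frg_\calE))$. These classes act on $\Hc^*(Y)$ by cup product.

\section{Hecke operators at a moving point}\label{s:op}
In this section we construct the operators $\nabla_z$. The stack $\calM$ may be very singular. So we prove all identities between cycles on a smooth local model, and then pull them back.

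\subsection{The local model}

\begin{cons}\label{cons:local}
For $N\geq1$, let $\frh_N$ classify triples $(y,\calE,\varphi)$. Here $y\in X$, $\calE$ is a $\calG$-torsor on the divisor $N(x+y)$, and $\varphi$ is a section of $\ad(\calE)(D)$ on this divisor. The stack $\frh_N$ is the quotient of a vector bundle over $X$ by a smooth affine group scheme. Hence it is smooth and irreducible.

A {\em modification} of a Higgs bundle $(\calE,\varphi)$ on the formal neighborhood of $x+y$ is another Higgs bundle $(\calE',\varphi')$ there, with an isomorphism between the two away from $x+y$. Bound the poles of this isomorphism by $m$, in a faithful representation of $G$. The bounded modifications form a projective scheme. For $N\gg m$ it depends only on the restriction of $(\calE,\varphi)$ to $N(x+y)$. We obtain a projective morphism $p:\frr_{m,N}\to\frh_N$. For $N\gg m,N'$, recording $(\calE',\varphi')$ gives a second morphism $q:\frr_{m,N}\to\frh_{N'}$.

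Increasing $N$ changes $p$ by a smooth base change with irreducible fibers. Increasing $m$ gives a closed embedding. We therefore suppress $m$ and $N$, as in \cite{BFN}, and write $p,q:\frr\to\frh$. We put
\[
\Corr^j=\varinjlim\textup{H}^j(\frr,p^!\Ql)=\varinjlim\textup{H}^{\textup{BM}}_{2\dim\frh-j}(\frr).
\]
Composition of modifications makes $\Corr^*$ a graded algebra.

Using only the point $x$, we get in the same way $\frr_x\rightrightarrows\frh_x$ and an algebra $\Corr^*_x$. Using only a fixed point $y\neq x$, we get $\frr_y\rightrightarrows\frh_y$. The fiber of $\frr\rightrightarrows\frh$ over $y\neq x$ is the product of these two models. The fiber over $y=x$ is $\frr_x\rightrightarrows\frh_x$.
\end{cons}

Pull $p$ back along the restriction map $\calM\times X\to\frh$. By Beauville--Laszlo gluing, the result is the stack of global modifications at $x+y$. Each bounded part of it is proper over $\calM\times X$ for both projections. If $Y$ is Hecke-stable, the two preimages of $Y\times X$ have the same points. By App. \ref{s:corr}, the formula
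\[
u_\#=p^u_!\circ q^*
\]
therefore gives an action of $\Corr^*$ on $\Hc^*(Y\times X)$. In the same way $\Corr^*_x$ acts on $\Hc^*(Y)$. These actions commute with restriction to closed Hecke-stable substacks, and with extension by zero from open ones.

\subsection{The algebra of top-dimensional cycles}

\subsubsection{The strata}\label{sss:strata}
Stratify $\frr_x$ by the relative position of $\calE$ and $\calE'$. The strata are indexed by $\tilW$. A stratum lies over a Schubert cell of some dimension $l$. Over a point $h\bI$ of this cell, the condition on $\varphi$ is that it belongs to $\Lie\bI\cap\Ad(h)\Lie\bI$, which has codimension $l$ in $\Lie\bI$. So each stratum is smooth and irreducible, of dimension $\dim\frh_x$.

In the same way $\frr_y$ has smooth irreducible strata $\frr_\lambda$ of dimension $\dim\frh_y$, indexed by dominant coweights. We normalize them as follows. We say that $\calE$ is a modification of $\calE'$ {\em of type $\lambda$} if a frame of $\calE$ is obtained from a frame of $\calE'$ by an element of $G[[t]]t^{-\lambda}G[[t]]$. For a torus this would mean $\calE=\calE'(\lambda y)$. The stratum $\frr_\lambda$ lies in a stack that is smooth over $\frh_y$ of relative dimension $\langle2\rho,\lambda\rangle$. It is cut out there by a transverse section of a vector bundle of the same rank.

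Let $\frh_x^{\rs}$ be the open locus where $\varphi(x)$ is regular semisimple. There $(\calE,\varphi)$ is canonically induced from a $T$-torsor with a $\frt$-valued Higgs field. The group $\tilW$ acts on such data: $W$ acts through $T$, and $\nu\in\xcoch(T)$ twists the torsor by $\nu x$. An element of $G((t))$ that conjugates one regular element of $\frt((t))$ to another normalizes $T$. Hence the reduced stack of $\frr_x^{\rs}$ is the disjoint union of the graphs $\{(\calE,\varphi)=w(\calE',\varphi')\}$, one in each stratum. We write $\frr_w$ for the stratum containing the graph of $w\in\tilW$.

Likewise $\frr_\lambda^{\rs}$ is finite \'etale over $\frh_y^{\rs}$. After passing to the cameral cover, it is the union of the graphs of the twists by $\nu y$, for $\nu\in W\lambda$.

\begin{prop}\label{p:alg}
There are algebra isomorphisms
\[
\Corr^0_x\cong\Ql[\tilW],\qquad \Corr^0\cong\Ql[\tilW]\otimes R^W .
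\]
The element $w\otimes z_\lambda$ is the fundamental class of the closure of the family $\frr_w\times\frr_\lambda$ over $X-\{x\}$.
\end{prop}
\begin{proof}
The part of $\frr$ over $y=x$ has dimension $\dim\frh-1$. By \ref{sss:strata}, the stack $\frr$ therefore has dimension $\dim\frh$, and the stated classes form a basis of $\Corr^0$. Restriction to the locus where $y\neq x$ and both $\varphi(x)$ and $\varphi(y)$ are regular semisimple is an injective algebra homomorphism. On that locus the cycles are unions of graphs, and they compose by the group law. The same argument applies to $\Corr_x^0$.
\end{proof}

Thus $\tilW$ acts on $\Hc^*(Y)$ for every Hecke-stable $Y$. A simple reflection acts through the Steinberg correspondence of a group of semisimple rank one. So this is the Springer action of \cite{L96} and \cite{Y2}. The cycle $w\otimes1$ is the smooth pull-back of the closure of $\frr_w$. Hence it acts as $w\otimes\textup{id}$ on $\Hc^*(Y\times X)=\Hc^*(Y)\otimes\textup{H}^*(X)$.

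For $z\in R^W$, we write $z_X$ for the action of $1\otimes z$ on $\Hc^*(Y\times X)$. For $y\in X$, we write $z_y$ for the operator on $\Hc^*(Y)$ obtained from it by base change to $y$. Let $[x]\in\textup{H}^2(X)$ be the class of a point.

\begin{lemma}[Collision]\label{l:coll}
Let $z\in R^W$.
\begin{enumerate}
\item For every $y\in X$, the operator $z_y$ is the action of $z\in\Ql[\tilW]$.
\item For $\xi\in\xch(T)$, we have $\xi\circ z_X-z_X\circ\xi=(\partial_\xi z)\otimes[x]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may take $z=z_\lambda$. Let $\mathfrak{Z}\subset\frr$ be the irreducible cycle representing $1\otimes z$.

We first describe $\mathfrak{Z}$ over the strict henselization of a chart of $\frh$, at a point where $y=x$ and $\varphi(x)$ is regular semisimple. The cameral cover of the neighborhood of $x+y$ is then \'etale. Its section at $x$, given by the $B$-reduction, extends uniquely. So $(\calE,\varphi)$ is induced from a $T$-torsor $\calE_T$ with a $\frt$-valued Higgs field. For each $\nu\in W\lambda$, the equation $\calE_T=\calE'_T(\nu y)$ defines a section of $p$. These sections are disjoint, and $\mathfrak{Z}$ is their union. Over $y=x$, the section indexed by $\nu$ becomes $\frr_\nu^{\rs}$.

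(1) The base change of $[\mathfrak{Z}]$ to $y=x$ is an element of $\Corr_x^0$, so it is determined by its regular semisimple part. By the description above it equals $\sum_\nu e^\nu=z$. This proves the claim for $y=x$. The operator $z_y$ does not depend on $y$, because the restriction map $\Hc^*(Y\times X)\to\Hc^*(Y\times\{y\})$ does not.

(2) On $\mathfrak{Z}$, the two pull-backs of the line bundle attached to $\xi$ are canonically isomorphic where $y\neq x$. Hence $(p^*\xi-q^*\xi)\cap[\mathfrak{Z}]$ is the class of the divisor of this isomorphism. This divisor is a top-dimensional cycle in $\frr_x$, so its multiplicities can be read on the regular semisimple locus. On the section indexed by $\nu$ the multiplicity is $\langle\xi,\nu\rangle$. Thus
\[
(p^*\xi-q^*\xi)\cap[\mathfrak{Z}]=\sum_{\nu\in W\lambda}\langle\xi,\nu\rangle\,[x]\cap(e^\nu\otimes1)
\]
in $\Corr^2$. Applying $(-)_\#$ gives the claim.
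\end{proof}

\subsection{The determinant class}

\begin{lemma}\label{l:theta}
There is a $W$-equivariant linear isomorphism $b:\xcoch(T)_\QQ\to\xch(T)_\QQ$ such that, as operators on $\Hc^*(Y)$,
\[
e^\nu\,\theta\,e^{-\nu}=\theta+b(\nu)\qquad\text{for all }\nu\in\xcoch(T).
\]
\end{lemma}
\begin{proof}
Let $s$ be an affine simple reflection, and let $\beta$ be the finite part of its root. Let $\pi_s:\Bun\to\Bun_s$ be the $\PP^1$-fibration to the corresponding stack of parahoric torsors. The Chern class $\tau$ of its relative tangent bundle is $\pm\beta$.

We first show that $\tau s+s\tau=0$. On the fiber square of a $\PP^1$-fibration, the product of the two relative tangent bundles is the line bundle of twice the diagonal. So $(p^*\tau+q^*\tau)\cap[\overline{\frr}_s]$ is the class of a divisor supported on $\overline{\frr}_s\cap\frr_1$. This intersection lies in the irreducible divisor $\{\beta(\varphi(x))=0\}$ of $\frr_1\cong\frh_x$. That divisor is principal, because $\calO(D)_x$ is a fixed line. So the class vanishes in $\Corr^2_x$.

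Now let $\eta\in\textup{H}^2(\Bun)$ have degree $d_s(\eta)$ on the fibers of $\pi_s$. Then $\eta-\frac12d_s(\eta)\tau$ is pulled back from $\Bun_s$, so it commutes with $s$. Therefore
\begin{equation}\label{eq:refl}
s\,\eta\,s^{-1}=\eta-d_s(\eta)\tau .
\end{equation}
For $\eta=\xi$ the right side is $\xi-\langle\xi,\beta^\vee\rangle\beta$.

An element of length zero in $\tilW$ acts through an automorphism of $\Bun$. It acts on the classes $\xi$ through its image in $W$. It changes $\theta$ by the relative determinant of two $\bI$-stable lattices, which is a class of the form $\xi$.

It follows that $\xcoch(T)$ commutes with all the classes $\xi$, and that $e^\nu\theta e^{-\nu}-\theta$ is multiplication by such a class. This operator is therefore additive in $\nu$. It is also $W$-equivariant, since $d_s(\theta)=0$ for the finite simple reflections.

Finally, let $s$ be the remaining simple reflection of a simple factor of $G$. Along a fiber of $\pi_s$, the bundle $\frg_\calE$ moves in a nonconstant family of lattices, and $\pm\theta$ is the Pl\"ucker class. So $d_s(\theta)\neq0$. By (\ref{eq:refl}), $e^{\beta^\vee}\theta e^{-\beta^\vee}=\theta+k\beta$ with $k=\pm d_s(\theta)$. Let $b$ be the $W$-equivariant isomorphism with $b(\beta^\vee)=k\beta$ for each simple factor. The formula holds on the $W$-orbits of these coroots, and hence everywhere by additivity.
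\end{proof}

\subsection{The gradient operators}
For $z\in R^W$, let $\grad z$ be the derivation of $R$ given by
\[
(\grad z)(e^\nu)=(\partial_{b(\nu)}z)\,e^\nu .
\]
This is the vector field on $\Td$ that corresponds to $dz$ under the nondegenerate $W$-invariant form $b$.

\begin{cons}
Let $\textup{pr}:Y\times X\to Y$ be the projection. We define
\[
\Phi_z=\textup{pr}_!\circ z_X\circ\textup{pr}^*:\Hc^i(Y)\to\Hc^{i-2}(Y),\qquad \nabla_z=[\Phi_z,\theta].
\]
The operator $\nabla_z$ preserves each $\Hc^i(Y)$.
\end{cons}

\begin{theorem}\label{th:conn}
For every Hecke-stable $Y$, every $z\in R^W$ and every $r\in R$, we have $[\nabla_z,r]=(\grad z)(r)$ on $\Hc^i(Y)$.
\end{theorem}
\begin{proof}
By Prop. \ref{p:alg}, the operator $\Phi_z$ commutes with $\tilW$. Integrating Lem. \ref{l:coll}(2) over $X$ gives $[\xi,\Phi_z]=\partial_\xi z$. So Lem. \ref{l:theta} gives
\[
e^\nu\,\nabla_z\,e^{-\nu}=[\Phi_z,\theta+b(\nu)]=\nabla_z-\partial_{b(\nu)}z .
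\]
This is the assertion for $r=e^\nu$, and the general case follows by linearity.
\end{proof}

\section{Finite generation}\label{s:fg}
In this section $Y$ is the preimage of a locally closed subset of $\calA$. We show that $z_\alpha$ identifies the cohomology of a very unstable stratum of $Y$ with that of the next stratum in the direction $\lambda_\alpha$. By Lem. \ref{l:coll}(1), we may compute the action of $R^W$ at a fixed point $y\neq x$.

\subsection{Harder--Narasimhan strata}
We recall the following facts from \cite{Sch}. A $G$-torsor $\calE$ has a unique {\em canonical reduction}. This is a reduction to a standard parabolic subgroup whose Levi torsor is semistable, and whose slope $\mu(\calE)\in\xcoch(T)_\QQ$ is strictly dominant for that parabolic. Every reduction of $\calE$ to a standard parabolic has slope $\leq\mu(\calE)$. The locus $\mu(\calE)=\mu$ is locally closed, of finite type, and isomorphic to the corresponding stack of reductions. We write $Y^\mu$ for its preimage in $Y$.

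All slopes lie in a fixed lattice. Let $\hgt$ be a positive multiple of $\langle\rho,-\rangle$ that takes integer values on this lattice. The substack $Y^{\leq N}$ where $\hgt\mu(\calE)\leq N$ is open and of finite type. Its closed part $Y^{=N}$ is the disjoint union of the $Y^\mu$ with $\hgt\mu=N$.

Suppose that $\langle\alpha,\mu(\calE')\rangle>0$. Choose a frame of $\calE'$ near $y$ adapted to the canonical reduction, and multiply it by $t^{-\lambda_\alpha}$. The resulting modification does not depend on the frame. We call it the {\em canonical modification}. It twists the Levi torsor by the central coweight $\lambda_\alpha$, so its slope is $\mu(\calE')+\lambda_\alpha$.

\begin{lemma}\label{l:mod}
Let $\calE$ be a modification of $\calE'$ at $y$ of type $\leq\lambda$. Then $\mu(\calE)\leq\mu(\calE')+\lambda$. If $\lambda=\lambda_\alpha$ and $\langle\alpha,\mu(\calE')\rangle>0$, then equality holds only for the canonical modification.
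\end{lemma}
\begin{proof}
The canonical reduction of $\calE$, restricted to $X-\{y\}$, extends to a reduction of $\calE'$. Let $L$ be its Levi subgroup, and choose a frame of $\calE'$ adapted to it. By the Iwasawa decomposition, $\calE$ is given by an element of $U_\Delta((t))\,t^{-\nu}G[[t]]$. The coweight $\nu$ lies in the convex hull of $W\lambda$, and if $\nu=\lambda$ the element lies in $t^{-\lambda}G[[t]]$ (\cite[Th. 3.2]{MV}).

Let $\bar\nu$ be the average of $\nu$ over $W_L$. The reduction of $\calE'$ has slope $\mu(\calE)-\bar\nu$. Hence
\[
\mu(\calE)\leq\mu(\calE')+\bar\nu\leq\mu(\calE')+\lambda .
\]

In the case of equality we have $\bar\nu=\lambda$. Since $\lambda$ is an extreme point of the convex hull, $\nu=\lambda$. So $\calE$ is given by $t^{-\lambda}$, and the two Levi torsors differ by a central twist. The reduction of $\calE'$ thus has a semistable Levi torsor and slope $\mu(\calE')$. Under the last hypothesis, $\mu(\calE')$ and $\mu(\calE)$ define the same parabolic subgroup. So this is the canonical reduction of $\calE'$.
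\end{proof}

Put $c=2g+2+|\deg D|$. We call a dominant slope $\mu$ {\em $I$-deep} if $\langle\alpha,\mu\rangle>c$ for all $\alpha\in I$. In this case the canonical reduction induces a reduction to $Q=Q_I=LU$. We stratify $\calM^\mu$ further into pieces $\calM^{\mu,w}$, according to the position $w\in Q\backslash G/B$ of the Borel reduction at $x$.

\begin{lemma}\label{l:deep}
Let $\mu$ be $I$-deep. On $\calM^{\mu}$ the Higgs field takes values in $\frq=\Lie Q$. Passing to the Levi quotient gives a smooth surjective morphism over $\calA$,
\[
r:\calM^{\mu,w}\to\calM_L^\mu .
\]
Each fiber of $r$ is the quotient of an affine space by a unipotent group, and has dimension $e=\deg D\cdot\dim U$.
\end{lemma}
\begin{proof}
The bundle associated with $\frg/\frq$ has all its slopes $<-c$. So it has no sections after twisting by $D$. This proves the first claim.

Fix a point $(\calE_L,\varphi_L)$ of $\calM_L^\mu$. The lifts of the parabolic torsor $\calE_L$ with position $w$ are the torsors under a unipotent group scheme $\calU$ on $X$. It is the dilatation of $U_{\calE_L}$ at $x$ along $U\cap wBw^{-1}$. It has a filtration by vector bundles, each of which contains a subsheaf of full rank with all slopes $>c-1$. Therefore $\textup{H}^1$ vanishes for these bundles. It also vanishes for their twists by $D$ and by $D-y_1-y_2$, for any points $y_1,y_2$.

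So every $\calU$-torsor is trivial, and the Higgs fields lifting $\varphi_L$ form an affine space. The fiber of $r$ is
\begin{equation}\label{eq:fiber}
\big[\,\big(\varphi_L+\textup{H}^0(X,(\Lie\calU)(D))\big)\,\big/\,\textup{H}^0(X,\calU)\,\big].
\end{equation}
Its dimension is $e$ by Riemann--Roch. By cohomology and base change, the same description holds locally in families. Hence $r$ is smooth.
\end{proof}

\subsection{The leading term of a Hecke operator}

\subsubsection{Two graded modules}\label{sss:rees}
Let $P$ be the polynomial ring on the $z_\alpha$, with $z_\alpha$ placed in degree $\hgt\lambda_\alpha$. Put
\[
\mathsf{F}^i=\bigoplus_N\Hc^i(Y^{\leq N}),\qquad \mathsf{E}^i=\bigoplus_N\Hc^i(Y^{=N})=\bigoplus_\mu\Hc^i(Y^\mu).
\]
Extension by zero gives an operator $\hbar$ of degree one on $\mathsf{F}^i$, and $\Hc^i(Y)=\mathsf{F}^i/(\hbar-1)$.

Consider a top-dimensional cycle on $\frr_y$ supported on the modifications of type $\leq\lambda$, and let $h=\hgt\lambda$. On the corresponding global correspondence, Lem. \ref{l:mod} shows that $q^{-1}(Y^{\leq N})$ is an open substack of $p^{-1}(Y^{\leq N+h})$. So the cycle defines an operator of degree $h$ on $\mathsf{F}^i$, which commutes with $\hbar$.

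The intersection $q^{-1}(Y^{\leq N})\cap p^{-1}(Y^{=N+h})$ is closed in $q^{-1}(Y^{=N})$ and open in $p^{-1}(Y^{=N+h})$. So the cycle also defines an operator on $\mathsf{E}^i$. By Lem. \ref{l:mod}, this operator sends $\Hc^i(Y^\mu)$ to $\Hc^i(Y^{\mu+\lambda})$.

Both constructions respect composition. The identity $z_\alpha z_\beta=z_\beta z_\alpha$ holds among the cycles of type $\leq\lambda_\alpha+\lambda_\beta$. Hence $\mathsf{F}^i$ is a graded $P[\hbar]$-module, and $\mathsf{E}^i$ is a graded $P$-module. By base change and the long exact sequence of a closed substack, restriction gives an injection of $P$-modules
\begin{equation}\label{eq:inj}
\mathsf{F}^i/\hbar\mathsf{F}^i\hookrightarrow\mathsf{E}^i .
\end{equation}

\begin{prop}\label{p:iso}
If $\langle\alpha,\mu\rangle>c$, then $z_\alpha:\Hc^i(Y^\mu)\to\Hc^i(Y^{\mu+\lambda_\alpha})$ is an isomorphism.
\end{prop}
\begin{proof}
Put $\lambda=\lambda_\alpha$, and apply Lem. \ref{l:deep} with $I=\{\alpha\}$. Let $C$ be the correspondence between the two strata. By Lem. \ref{l:mod}, it consists of canonical modifications. The Higgs field of a point of $Y^\mu$ lies in $\frq$, and $\Ad(t^\lambda)$ preserves $\frq[[t]]$. So the Higgs field stays regular on the canonical modification. Hence $q$ identifies $C$ with $Y^\mu$, up to nilpotents. Our map is then the Gysin map of $p:Y^\mu\to Y^{\mu+\lambda}$.

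The morphism $p$ preserves the position $w$ at $x$. By the five lemma we may fix $w$. Since $Y$ is a preimage from $\calA$, we have $Y^{\mu,w}=r^{-1}(Y_L^\mu)$, and likewise for $\mu+\lambda$. The morphism $p$ covers the isomorphism $Y_L^\mu\cong Y_L^{\mu+\lambda}$ given by the central twist. On both sides $r_!\Ql\cong\Ql[-2e]$, by Lem. \ref{l:deep}. The Gysin map is induced by a morphism between these two complexes, and it suffices to check that this morphism is nonzero on each stalk.

Let $p:F'\to F$ be the map between two corresponding fibers of $r$. Both are smooth and irreducible of dimension $e$. By \ref{sss:strata}, $F'$ is set-theoretically the zero locus of a section of a vector bundle of rank $\langle2\rho,\lambda\rangle$, on a stack that is smooth over $F$ of that same relative dimension. The Gysin class is the refined Euler class of this section. The zero locus has the expected dimension, so this class is a positive multiple of $[F']$. Hence $\Hc^{2e}(F')\to\Hc^{2e}(F)$ is nonzero.
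\end{proof}

\subsubsection{Cones of slopes}\label{sss:cones}
The set of dominant slopes is a finite disjoint union of {\em cones}
\[
\mu_0+\sum_{\alpha\in I}\ZZ_{\geq0}\lambda_\alpha,\qquad I=\{\alpha:\langle\alpha,\mu_0\rangle>c\}.
\]
Indeed, we take all $\mu_0$ with $\langle\alpha,\mu_0\rangle\leq c+\langle\alpha,\lambda_\alpha\rangle$ for every $\alpha$. By Prop. \ref{p:iso}, the cohomology $\Hc^*(Y^\mu)$ is constant along each cone.

\begin{theorem}\label{th:fg}
The $P[\hbar]$-module $\mathsf{F}^i$ is finitely generated. In particular, $\Hc^i(Y)$ is a finitely generated $R$-module.
\end{theorem}
\begin{proof}
By \ref{sss:cones}, the $P$-module $\mathsf{E}^i$ is generated by finitely many of the finite-dimensional spaces $\Hc^i(Y^{\mu_0})$. Since $P$ is noetherian, (\ref{eq:inj}) shows that $\mathsf{F}^i/\hbar\mathsf{F}^i$ is finitely generated. The graded Nakayama lemma finishes the proof.
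\end{proof}

\section{The spectrum}\label{s:spec}
We now combine the two previous sections. The operators $\nabla_z$ determine the shape of the associated subvarieties, and the behavior at infinity restricts their Levi subgroups. We keep the assumption on $Y$ from Sec. \ref{s:fg}.

\subsection{Associated subvarieties}
The first half of the next proof is Seidenberg's argument (\cite{Sei}).

\begin{prop}\label{p:ass}
Let $H$ be a finitely generated $R$-module. Suppose that for each $z\in R^W$ there is a linear operator $\nabla_z$ on $H$ with $[\nabla_z,r]=(\grad z)(r)$ for all $r\in R$. Then every associated subvariety of $H$ is endoscopic.
\end{prop}
\begin{proof}
Let $\mathfrak{p}$ be an associated prime, and put $\delta=\grad z$. We claim that $\delta(\mathfrak{p})\subset\mathfrak{p}$. The operator $\nabla_z$ extends to $H_{\mathfrak{p}}$ by the Leibniz rule. It preserves the submodule $H'$ of elements killed by a power of $\mathfrak{p}$, because $\delta(\mathfrak{p}^{k+1})\subset\mathfrak{p}^k$. The module $H'$ is nonzero and has finite length. For $r\in\mathfrak{p}$, let $k\geq1$ be minimal with $r^kH'=0$. On $H'$ we have
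\[
0=[\nabla_z,r^k]=k\,r^{k-1}\delta(r).
\]
So $\delta(r)$ is not a unit in $R_{\mathfrak{p}}$, which proves the claim.

Thus all the vector fields $\grad z$ are tangent to the subvariety $V$ defined by $\mathfrak{p}$. Let $\kappa$ be a general point of $V$, with stabilizer $W'\subset W$. Then $V\subset(\Td)^{W'}$.

Every $W'$-invariant covector at $\kappa$ is the differential of some $z\in R^W$. Indeed, choose a function with that differential at $\kappa$ and zero differential at the other points of $W\kappa$, and average it over $W$. Since $b$ is nondegenerate and $W$-equivariant, the vectors $(\grad z)_\kappa$ span the tangent space of $(\Td)^{W'}$. Hence $\dim V\geq\dim(\Td)^{W'}$, and $V$ is a connected component of this group.
\end{proof}

\subsection{The Levi subgroups}
Filter $\Hc^i(Y)$ by the images of the $\Hc^i(Y^{\leq N})$. Let $H$ be a subquotient of this $R$-module, with the induced filtration. By Th. \ref{th:fg}, the Rees module of $H$ is finitely generated over $P[\hbar]$. Since $R$ is finite over $P$, the dimension of the $N$-th step of the filtration grows like $N^{\dim\Supp H}$. By (\ref{eq:inj}), the $P$-module $\gr H$ is a subquotient of $\mathsf{E}^i$.

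\begin{lemma}\label{l:infty}
If $\Supp H$ contains a translate $\kappa Z(L_I^\vee)^\circ$, then $z_I=\prod_{\alpha\in I}z_\alpha$ is not nilpotent on $\gr H$.
\end{lemma}
\begin{proof}
Suppose that it is nilpotent. Then a power of $z_I$ maps the Rees module into $\hbar$ times itself. By the Cayley--Hamilton theorem, $H$ is killed by an element
\[
u=z_I^k+(\text{terms of lower degree})\in P.
\]

Let $\chi$ be the sum of the roots of $U_I$. It is dominant, and it is a cocharacter of $Z(L_I^\vee)^\circ$. The Laurent polynomial $z_\alpha(\kappa\chi(s))$ has degree in $s$ at most $\langle\chi,\lambda_\alpha\rangle$, and this is at most $\langle2\rho,\lambda_\alpha\rangle$.

For $\alpha\in I$ the degree is exactly $\langle2\rho,\lambda_\alpha\rangle$. Indeed, $\langle\chi,\lambda_\alpha\rangle=\langle2\rho,\lambda_\alpha\rangle$ in this case. Every other $\nu\in W\lambda_\alpha$ satisfies $\nu\leq\lambda_\alpha-\alpha^\vee$, and $\langle\chi,\alpha^\vee\rangle>0$.

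So $z_I^k$ has larger degree in $s$ than all the other terms of $u$. Therefore $u$ does not vanish on $\kappa Z(L_I^\vee)^\circ$, which is a contradiction.
\end{proof}

\begin{theorem}\label{th:spec}
\begin{enumerate}
\item[]
\item Every associated subvariety of $\Hc^i(Y)$ is endoscopic.
\item If $\Supp\Hc^i(Y)$ contains a translate of $Z(L^\vee)^\circ$, then $Y_L\neq\emptyset$.
\item Suppose that $Y\neq\emptyset$, and let $d$ be the largest $\dim Z(L)$ with $Y_L\neq\emptyset$. Then $\max_i\dim\Supp\Hc^i(Y)=d$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) follows from Th. \ref{th:conn}, Th. \ref{th:fg} and Prop. \ref{p:ass}.

(2) The support is $W$-stable, so we may assume that $L=L_I$. If $Y_L=\emptyset$, then $Y^\mu=\emptyset$ for all $I$-deep $\mu$, by Lem. \ref{l:deep}. A power of $z_I$ then kills $\mathsf{E}^i$. This contradicts Lem. \ref{l:infty}.

(3) The inequality $\leq$ follows from (1) and (2). If $d=0$, then $Y$ is nonempty and of finite type, and equality is clear. Assume that $d>0$.

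By Lem. \ref{l:deep} and central twisting, $d$ is the largest rank of a cone (\ref{sss:cones}) whose strata are nonempty. Let $m$ be the largest dimension of a stratum in a cone of rank $d$. Up to height $N$, there are at least $\epsilon N^d$ strata of dimension $m$, for some $\epsilon>0$ and all large $N$. Up to the same height, $\mathsf{E}^{2m+1}$ has dimension $O(N^{d-1})$. This dimension bounds the sum, over $N'\leq N$, of the ranks of the connecting maps
\[
\Hc^{2m}(Y^{=N'})\to\Hc^{2m+1}(Y^{\leq N'-1}).
\]
So outside a total codimension $O(N^{d-1})$, the classes in the groups $\Hc^{2m}(Y^{=N'})$ lift to $\Hc^{2m}(Y^{\leq N'})$.

Take an $m$-dimensional component of one of these $m$-dimensional strata, of height $N'$. Integration over its closure is a linear form on $\Hc^{2m}(Y)$. It vanishes on the classes from $Y^{\leq N'-1}$. On the classes from $Y^{\leq N'}$ it is integration over the component itself. These forms show that the $N$-th step of the filtration has dimension at least $\epsilon N^d-O(N^{d-1})$. Hence $\dim\Supp\Hc^{2m}(Y)\geq d$.
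\end{proof}

\section{The global nilpotent cone}\label{s:nilp}
In this section $D=K_X+x$ and $\calN=f^{-1}(0)$. We fix a square root $\omega^{1/2}$ of the canonical bundle $\omega$.

As a set, $\calN$ is the nilpotent cone in $T^*\Bun$. It is isotropic (\cite{Gi}; see \cite{NY} for parabolic structures) and contains the zero section. So it has dimension $n=\dim\Bun$. The space $\mathsf{H}=\Hc^{2n}(\calN)$ has a basis indexed by the $n$-dimensional components of $\calN$.

\subsection{Nilpotent covers}

\subsubsection{Birational induction}
A {\em nilpotent cover} is a homogeneous space $\tO=G/G'$, where $G_e^\circ\subset G'\subset G_e$ for a nilpotent element $e\in\frg$. Its {\em equivariant fundamental group} is $G'/G_e^\circ$. There are finitely many nilpotent covers.

Let $Q=LU$ be a parabolic subgroup, put $\fru=\Lie U$, and let $\tO_L\to\OO_L$ be a nilpotent cover for $L$. By \cite{LS}, the group $Q$ has a dense orbit in $\OO_L+\fru$, and $G_e^\circ\subset Q$ for $e$ in this orbit. The preimage $\Omega$ of this orbit in $\tO_L\times\fru$ is a single $Q$-orbit. The {\em birationally induced} cover is
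\[
\Bind(\tO_L)=G\times^Q\Omega .
\]
A cover is {\em birationally rigid} if it is not birationally induced from a proper Levi subgroup. By \cite[Sec. 2.4]{LMM}, birational induction is transitive and independent of $Q$. Moreover, every cover is birationally induced from a birationally rigid pair $(L,\tO_L)$, which is unique up to conjugacy.

\begin{defn}
Let $(\calE,\varphi)\in\calN$. Trivialize $\calE$ and $\omega^{1/2}$ on a small dense open subset $X'\subset X$. Then $\varphi$ becomes a map from $X'$ to a nilpotent orbit $\OO=G/G_e$. The pull-back of $G/G_e^\circ\to\OO$ has a monodromy group $G'/G_e^\circ$, defined up to conjugacy. The cover $G/G'$ is the {\em type} of $(\calE,\varphi)$.
\end{defn}

The type does not depend on the trivializations, because the action of $G$ and scaling by squares both lift to $G/G_e^\circ$. We order types first by closure of orbits, and then by inclusion of monodromy groups up to conjugacy.

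The type is constructible in families, by generic topological triviality. It is also lower semicontinuous, because a loop along which $\varphi$ lies in $\OO$ persists for nearby Higgs fields with the same generic orbit. So the points of type $\tO$ form a locally closed Hecke-stable substack $\calN_{\tO}$. We put
\[
\mathsf{H}_{\tO}=\Hc^{2n}(\calN_{\tO}).
\]
This space has a basis indexed by the $n$-dimensional components of $\calN$ of generic type $\tO$. The $\mathsf{H}_{\tO}$ are therefore the graded pieces of a $\tilW$-stable filtration of $\mathsf{H}$.

\subsection{Components of a given type}

\begin{lemma}\label{l:bind}
In the situation of Lem. \ref{l:deep}, let $(\calE_L,\varphi_L)\in\calN_L^\mu$ have type $\tO_L$. Then a general point of its fiber under $r$ has type $\Bind(\tO_L)$.
\end{lemma}
\begin{proof}
By (\ref{eq:fiber}), the points of the fiber are $\varphi_L+\sigma$, where $\sigma\in\Sigma=\textup{H}^0(X,(\Lie\calU)(D))$. Trivialize everything on a small dense open subset $X'\subset X-\{x\}$, and lift $\varphi_L$ to a map $X'\to\tO_L$.

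Choose a point of $\Omega$, with images $e\in\frg$ and $e_L\in\OO_L$. Then $\Omega'=Q/G_e^\circ$ is a Galois cover of $\Omega$. Its Galois group is the equivariant fundamental group of $\Bind(\tO_L)$. We must show that for general $\sigma$, the pull-back of $\Omega'$ along $\varphi_L+\sigma$ is nonempty and irreducible.

The variety $\mathcal{W}=X'\times_{\tO_L}\Omega'$ is irreducible. Indeed, $\Omega'\to\tO_L$ factors through a smooth surjection $\Omega'\to L/L_{e_L}^\circ$ with connected fibers. The curve $X'\times_{\tO_L}L/L_{e_L}^\circ$ is connected by the definition of the type.

The pull-backs in question form a smooth family of curves $\mathcal{C}\to\Sigma$. The sections in $\Sigma$ take arbitrary values at any two distinct points of $X'$, by the vanishing in the proof of Lem. \ref{l:deep}. So the dense open part of $\mathcal{C}\times_\Sigma\mathcal{C}$ lying over pairs of distinct points is an affine space bundle over an open subset of $\mathcal{W}\times\mathcal{W}$. Hence $\mathcal{C}\times_\Sigma\mathcal{C}$ is irreducible, and the generic fiber of $\mathcal{C}\to\Sigma$ is geometrically irreducible.
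\end{proof}

\begin{lemma}\label{l:exist}
Suppose that the equivariant fundamental group $\Gamma$ of $\tO_L$ is generated by at most $g$ elements. Then $\calN_L$ contains an irreducible locally closed substack of type $\tO_L$ and of dimension $n_L=(g-1)\dim L+\dim L/(B\cap L)$.
\end{lemma}
\begin{proof}
Consider the stack of $L$-torsors $\calE$ with an $\omega$-valued Higgs field $\varphi$ that lies in $\OO_L$ at every point of $X$. Let $\mathfrak{l}_\calE$ be the adjoint bundle, and let $\mathfrak{z}\subset\mathfrak{l}_\calE$ be the centralizer of $\varphi$. The deformations of $(\calE,\varphi)$ are governed by $\mathbf{R}\Gamma(X,\mathfrak{z})$. So the stack is smooth of dimension $-\chi(\mathfrak{z})$.

The Kirillov--Kostant form is a perfect $\omega$-valued pairing on $\mathfrak{l}_\calE/\mathfrak{z}$. Hence $\chi(\mathfrak{l}_\calE/\mathfrak{z})=0$, and the dimension is $(g-1)\dim L$. Adding an arbitrary Borel reduction at $x$ gives a substack of $\calN_L$ of dimension $n_L$. The type is locally constant on it.

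It remains to find one point of type $\tO_L$. Complete $e_L$ to an $\mathfrak{sl}_2$-triple, with cocharacter $h$ and centralizer $C\subset L$. We have $\Gamma\subset\pi_0(C)$. Since $\pi_1(X)$ surjects onto a free group of rank $g$, there is a flat $C$-torsor whose monodromy in $\pi_0(C)$ is $\Gamma$. Twist the induced $L$-torsor by $h(\omega^{1/2})$, and take $\varphi=e_L$.
\end{proof}

\subsection{The spectrum of the top cohomology}

\begin{theorem}\label{th:nilp}
Let $\tO$ be birationally induced from the birationally rigid pair $(L,\tO_L)$.
\begin{enumerate}
\item Every associated subvariety of $\mathsf{H}_{\tO}$ is endoscopic. It is a translate of $Z(L'^\vee)^\circ$ for a Levi subgroup $L'$ containing a conjugate of $L$.
\item If the equivariant fundamental group of $\tO_L$ is generated by at most $g$ elements, then $\Supp\mathsf{H}_{\tO}$ contains a translate of $Z(L^\vee)^\circ$.
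\item Every irreducible representation of $\tilW$ is a subquotient of $\mathsf{H}$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) The module $\mathsf{H}_{\tO}$ is finitely generated, since it is a subquotient of $\mathsf{H}$. Th. \ref{th:conn} applies to $\calN_{\tO}$. So Prop. \ref{p:ass} gives the first claim.

For the second claim we may take $L'=L_I$. The module $\gr\mathsf{H}_{\tO}$ is graded by the generic slopes of the components, and $z_\alpha$ shifts this grading by $\lambda_\alpha$. By Lem. \ref{l:infty}, some $n$-dimensional component of generic type $\tO$ has an $I$-deep generic slope $\mu$. By Lem. \ref{l:deep}, a dense open part of this component is the preimage under $r$ of an irreducible substack of $\calN_{L'}^\mu$. By Lem. \ref{l:bind}, the cover $\tO$ is birationally induced from $L'$. Transitivity and uniqueness of the rigid pair now show that $L'$ contains a conjugate of $L$.

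(2) We may take $L=L_I$. Take the substack of Lem. \ref{l:exist}, and shrink it so that it has a constant slope $\mu_0$. Twist it by the central coweights $\sum_{\alpha\in I}k_\alpha\lambda_\alpha$. This does not change the type. When all the $k_\alpha$ are large, the new slope is $G$-dominant and $I$-deep. The preimage under $r$ is then irreducible of dimension
\[
n_L+(2g-1)\dim U_I=n,
\]
and it has generic type $\tO$ by Lem. \ref{l:bind}.

So there are at least $\epsilon N^{|I|}$ components of generic type $\tO$ and height $\leq N$, for some $\epsilon>0$ and all large $N$. Hence $\dim\Supp\mathsf{H}_{\tO}\geq|I|$. By (1), a component of the support of this dimension has a Levi subgroup conjugate to $L$. The claim follows because the support is $W$-stable.

(3) Apply (2) to the regular orbit, for which $L=T$. This gives $\Supp\mathsf{H}=\Td$.

An irreducible representation of $\tilW$ is induced from a pair $(\kappa,\sigma)$, where $\kappa\in\Td$ and $\sigma$ is an irreducible representation of the stabilizer $W_\kappa$. Let $\mathfrak{m}$ be the ideal of $\kappa$. The module $\bigoplus_k\mathfrak{m}^k\mathsf{H}/\mathfrak{m}^{k+1}\mathsf{H}$ has full support on the tangent space at $\kappa$, on which $W_\kappa$ acts faithfully. Its restriction to a free orbit is a nonzero multiple of the regular representation of $W_\kappa$. So $\sigma$ occurs in $\mathfrak{m}^k\mathsf{H}/\mathfrak{m}^{k+1}\mathsf{H}$ for some $k$. By the Chinese remainder theorem, the $\tilW$-module induced from $\mathsf{H}/\mathfrak{m}^{k+1}\mathsf{H}$ is a quotient of $\mathsf{H}$. This proves the claim.
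\end{proof}

\begin{exam}\label{ex:small}
We end with two illustrations, which are not used in any proof above. For a simple reflection $s$, the operator $1+s$ is push-forward to the corresponding parahoric Hitchin stack, followed by pull-back. The fibers of this projection on $\calN$ are projective lines or double points.

Let $G=\SL(2)$. The endoscopic subvarieties of $\Td=\mathbb{G}_m$ are $\Td$, $\{1\}$ and $\{-1\}$. There are also three nilpotent covers.
\begin{itemize}
\item The regular orbit gives a module with support $\Td$.
\item The zero orbit gives one component, the zero section. It is a union of lines for both $s_0$ and $s_1$. Both reflections act by $-1$, and the support is $\{1\}$.
\item The double cover of the regular orbit gives one component. At its general point, $\varphi$ has no zero or pole, its kernel is $\omega^{1/2}$, and the Borel reduction is arbitrary. This component is a union of lines for $s_1$ but not for $s_0$. So $s_0s_1$ acts by $-1$, and the support is $\{-1\}$.
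\end{itemize}

Let $G=G_2$, and let $\OO$ be the minimal orbit. A Jacobson--Morozov dimension count as in \cite[Sec. 2.10]{BD} gives two components, one for each of the long affine simple reflections $s_0$ and $s_1$. Each is a union of lines for the other two simple reflections. It follows that $s_0s_1$ acts with order three. So the support is the set of elliptic elements with centralizer $\SL(3)$. Their conjugacy class in the dual group has dimension $6=\dim\OO$. This resembles the duality between rigid unipotent and rigid semisimple classes proposed by Gukov and Witten (\cite{GW}).
\end{exam}

\appendix

\section{Correspondences and compact supports}\label{s:corr}
We use the bivariant formalism of \cite{FM}, in the sheaf-theoretic form reviewed in \cite[App. A]{Y1}. All stacks in this appendix are of finite type. Direct limits give the general case.

\subsection{Gysin classes}
Let $p:C\to Y$ be a morphism. A class $u\in\textup{H}^j(C,p^!\Ql)$ is the same as a morphism $p_!\Ql\to\Ql[j]$. It gives a Gysin map
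\[
p_!^u:\Hc^i(C)\to\Hc^{i+j}(Y).
\]
Such classes can be composed, restricted to open substacks of $C$, pushed forward along proper maps over $Y$, and pulled back along any morphism $Y'\to Y$. Gysin maps are compatible with these operations. In particular, they commute with the long exact sequence of a closed substack of $Y$.

If $Y$ is smooth of pure dimension $n$, then $\textup{H}^j(C,p^!\Ql)=\textup{H}^{\textup{BM}}_{2n-j}(C)$. If moreover $\dim C\leq n$, the $n$-dimensional components of $C$ give a basis for $j=0$.

\subsection{Correspondences}
Suppose that we are also given a proper morphism $q:C\to Y'$. Then $u_\#=p_!^uq^*$ maps $\Hc^i(Y')$ to $\Hc^{i+j}(Y)$. This map does not change when $u$ is pushed forward along a proper morphism of correspondences. By proper base change, composition of correspondences gives composition of operators. For cohomology classes $\eta$ on $Y$ and $\eta'$ on $Y'$ of even degree, the projection formula gives
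\[
(p^*\eta\cap u)_\#=\eta\circ u_\#,\qquad (q^*\eta'\cap u)_\#=u_\#\circ\eta' .
\]

\begin{thebibliography}{HMMS}

\bibitem[BD]{BD} A. Beilinson, V. Drinfeld, {\em Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BV]{BV} R. Bezrukavnikov, Y. Varshavsky, {\em Affine Springer fibers and depth zero L-packets}, arXiv:2104.13123.

\bibitem[BM]{BM} W. Borho, R. MacPherson, {\em Repr\'esentations des groupes de Weyl et homologie d'intersection pour les vari\'et\'es nilpotentes}, C. R. Acad. Sci. Paris 292 (1981).

\bibitem[Bo]{Bo} T. Bozec, {\em Irreducible components of the global nilpotent cone}, arXiv:1712.07362.

\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, H. Nakajima, {\em Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal{N}=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).

\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, {\em Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. 3 (2015).

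\bibitem[FM]{FM} W. Fulton, R. MacPherson, {\em Categorical framework for the study of singular spaces}, Mem. Amer. Math. Soc. 243 (1981).

\bibitem[Ga]{Ga} D. Gaitsgory, {\em Construction of central elements in the affine Hecke algebra via nearby cycles}, Invent. Math. 144 (2001).

\bibitem[Gi]{Gi} V. Ginzburg, {\em The global nilpotent variety is Lagrangian}, Duke Math. J. 109 (2001).

\bibitem[GW]{GW} S. Gukov, E. Witten, {\em Rigid surface operators}, Adv. Theor. Math. Phys. 14 (2010).

\bibitem[HMMS]{HMMS} T. Hausel, A. Mellit, A. Minets, O. Schiffmann, {\em $P=W$ via $\mathcal{H}_2$}, arXiv:2209.05429.

\bibitem[HKW]{HKW} J. Hilburn, J. Kamnitzer, A. Weekes, {\em BFN Springer theory}, Comm. Math. Phys. 402 (2023).

\bibitem[LO]{LO} Y. Laszlo, M. Olsson, {\em The six operations for sheaves on Artin stacks II: adic coefficients}, Publ. Math. IH\'ES 107 (2008).

\bibitem[La]{La} G. Laumon, {\em Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).

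\bibitem[LMM]{LMM} I. Losev, L. Mason-Brown, D. Matvieievskyi, {\em Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.

\bibitem[L96]{L96} G. Lusztig, {\em Affine Weyl groups and conjugacy classes in Weyl groups}, Transform. Groups 1 (1996).

\bibitem[LS]{LS} G. Lusztig, N. Spaltenstein, {\em Induced unipotent classes}, J. London Math. Soc. 19 (1979).

\bibitem[Ly]{Ly} S. Lysenko, {\em Fourier coefficients and a filtration on $\mathrm{Shv}(\mathrm{Bun}_G)$}, arXiv:2208.13500.

\bibitem[MV]{MV} I. Mirkovi\'c, K. Vilonen, {\em Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. 166 (2007).

\bibitem[NY]{NY} D. Nadler, Z. Yun, {\em The global nilpotent cone for universal curves}, arXiv:2603.01261.

\bibitem[Ng]{Ngo} B. C. Ng\^o, {\em Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Po]{Po} A. Polishchuk, {\em Lie symmetries of the Chow group of a Jacobian and the tautological subring}, J. Algebraic Geom. 16 (2007).

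\bibitem[Sch]{Sch} S. Schieder, {\em The Harder--Narasimhan stratification of the moduli stack of $G$-bundles via Drinfeld's compactifications}, arXiv:1212.6814.

\bibitem[Sei]{Sei} A. Seidenberg, {\em Differential ideals in rings of finitely generated type}, Amer. J. Math. 89 (1967).

\bibitem[Ser]{Ser} N. Seroux, {\em Counting irreducible components of the semistable global nilpotent cone}, arXiv:2610.26085.

\bibitem[Su]{Su} T. Su, {\em The $P=W$ conjecture for reductive groups}, arXiv:2611.39492.

\bibitem[Xue]{Xue} C. Xue, {\em Finiteness properties of cohomology groups of stacks of shtukas as modules over Hecke algebras, and applications}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).

\bibitem[Y1]{Y1} Z. Yun, {\em Towards a global Springer theory I: the affine Weyl group action}, arXiv:0810.2146.

\bibitem[Y2]{Y2} Z. Yun, {\em Global Springer theory}, Adv. Math. 228 (2011).

\bibitem[Y3]{Y3} Z. Yun, {\em The spherical part of the local and global Springer actions}, Math. Ann. 359 (2014).

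\end{thebibliography}

\end{document}
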